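# The capacity of causal adversarial channels is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A causal jammer chooses the state of a memoryless channel after seeing the past and current inputs. Zhang, Jaggi, Langberg and Sarwate gave a capacity formula for state-deterministic channels with one jamming cost. We show by an explicit example that this formula is false. We then show that the general problem has no effective exact solution. For state-deterministic channels with three jamming costs, it is undecidable whether the capacity equals a given integer. It is also undecidable whether shared randomness increases the capacity. Under Schanuel's conjecture, no general single-letter or finite-letter formula exists.

## 1. Introduction

### 1.1 Model

In this paper a *channel* consists of:

- finite alphabets $\mathcal X,\mathcal S,\mathcal Y$ and a map $W:\mathcal X\times\mathcal S\to\mathcal Y$;
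- a rational polytope of permitted input types;
- finitely many costs $c_i:\mathcal S\to\mathbb Q_{\ge0}$, with rational budgets $\Lambda_i$.

These are state-deterministic arbitrarily varying channels (AVCs).

Alice uses private randomness to encode a message as a word of permitted type. James knows the code. He chooses the state $\sigma_t$ from $x_1,\dots,x_t$ and his own randomness, keeping the average of each $c_i$ over the block at most $\Lambda_i$. Bob decodes from the symbols $y_t=W(x_t,\sigma_t)$.

The capacity $C$ is the supremum of the rates, in bits, achievable with vanishing error against every such jammer. Our coding theorems hold for maximal error, even if James knows the message. Our converses hold for average error, even if he does not.

### 1.2 Previous results

For a jammer who does not see the input, Csiszár and Narayan [CN] gave a single-letter formula. For a jammer who sees the whole input in advance, the problem contains Shannon's zero-error capacity problem [A].

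The causal model has appeared to be on the tractable side. Following the converses in [DJLS, BS], Chen, Jaggi and Langberg found the capacities for binary and $q$-ary errors and erasures [CJL1, CJL2]. Further models were treated in [LDJLS, SRL].

The most general statement is that of Zhang, Jaggi, Langberg and Sarwate [ZJLS]. It concerns channels with one cost and a noiseless state of cost zero.

Divide the block into $K$ equal chunks, with input laws $P_1,\dots,P_K$ whose average is permitted. A *babble-and-push attack* consists of an integer $0\le k\le K$, kernels $V_t(\sigma|x)$ for $t\le k$, and kernels $V_t(\sigma|x,x')$ for $t>k$. The latter must make the output law symmetric in $x,x'$. The attack's cost is the average over $t$ of the expected state cost, with $x,x'$ independent of law $P_t$. Its value is $\frac1K\sum_{t\le k}I(X_t;Y_t)$. Put
$$C_{\rm bp}=\limsup_{K\to\infty}\ \max_{P_1,\dots,P_K}\ \min_{\text{attacks of cost}\le\Lambda}\ \text{value}.$$
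The main result of [ZJLS] asserts that $C=C_{\rm bp}$.

Undecidability is known for channels with memory [EP] and for network coding [Li]. Symmetrizability of an AVC is undecidable when its entries are given as computable real numbers [BSP], but for rational entries it is a linear program. To my knowledge, no undecidability theorem was known for the capacity of a classical memoryless single-user channel given by finite rational data.

### 1.3 New results

**Theorem 1.** There is a channel satisfying all the hypotheses of [ZJLS] for which $C_{\rm bp}\le121$ and $C\ge123$.

A function $h:2^{[N]}\to\mathbb R$ is *almost entropic* if it is a limit of functions $I\mapsto H(\xi_i:i\in I)$, where the $\xi_i$ are finite-valued random variables. Our main result is the following.

**Theorem 2.** From a monotone function $h:2^{[N]}\to\mathbb Z_{\ge0}$ with $h(\emptyset)=0$, one can compute a channel $W_h$ and an integer $R$ with these properties.

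1. The channel has three costs and a noiseless state of cost zero.
2. If Alice and Bob share randomness hidden from James, its capacity is $R$.
3. Without shared randomness, $C(W_h)=R$ if $h$ is almost entropic, and $C(W_h)<R$ otherwise.

Yashfe [Y, Theorem 1], building on [KY], proved that no algorithm decides whether a given integer-valued $h$ is almost entropic.

By a *finite-letter formula* we mean an algorithm that turns a channel into a finite expression for its capacity. The expression may use rational numbers, arithmetic, entropies, and nested suprema and infima over distributions on specified finite sets, constrained by inequalities between such expressions. The number of letters and the auxiliary alphabet sizes may be any computable functions of the channel.

**Corollary 3.** For channels with three costs and a noiseless state of cost zero:

1. It is undecidable whether $C$ equals a given integer.
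2. It is undecidable whether shared randomness increases the capacity.
3. If Schanuel's conjecture holds, there is no finite-letter formula for $C$.

The proofs borrow several ideas. Sampling a false codeword from Bob's posterior comes from [DJLS], and combining Ramsey's theorem with Plotkin averaging comes from [WBBJ]. Fresh randomness in each chunk, used to prune a short list, comes from [CJL1]. Type classes realize entropy functions as in [CY]. Entropy functions were embedded in network problems in [CG].

## 2. The counterexample

All our channels are *set channels*. Each state $\sigma$ has a set $E_\sigma\subseteq\mathcal X$, the output alphabet is $\mathcal X\sqcup\mathcal S$, and
$$W(x,\sigma)=\begin{cases}\sigma&\text{if }x\in E_\sigma,\\ x&\text{otherwise.}\end{cases}$$
There is always an *idle* state, with empty set and zero cost. For any two distinct symbols $x,x'$ there is a *pair state*, with set $\{x,x'\}$.

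A symbol $x$ *fits* an output $y$ if $y=x$, or if $y$ is a state whose set contains $x$. The transmitted word always fits the output. The cost of an output word is the total cost of the states appearing in it. This is at most what James paid.

**Proof of Theorem 1.** Let $\Sigma=\{0,1\}^{64}$ and $\mathcal X=\Sigma^5$, with no input constraint. Write a symbol as $(x^1,\dots,x^5)$. The budget is $\Lambda=2$. The non-idle states are as follows.

- For each value of $(x^1,x^4)$, the set of symbols with that value is a state of cost 2.
- A pair state costs 3 if its two symbols have different first coordinates, and 4 otherwise.

*Upper bound on $C_{\rm bp}$.* Given $P_1,\dots,P_K$, let $\varphi_t=\max_vP_t(x^1=v)$, and let $\varphi$ be the average of the $\varphi_t$. Under $P_t$ we have $H(x^1)\le1+64(1-\varphi_t)$. Playing the states of cost 2 throughout therefore has value at most $129-64\varphi$.

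Alternatively, James idles for $k=\lceil K(1+\varphi)/3\rceil$ chunks. He then plays the pair state $\{x,x'\}$, or idles if $x=x'$. This kernel makes the output symmetric. Two independent samples from $P_t$ share their first coordinate with probability at most $\varphi_t$. So the cost is at most $3(1-k/K)+\varphi\le2$, and the value is at most $320k/K$.

If $\varphi\ge1/8$, the first attack has value at most 121. Otherwise the second has value at most $120+320/K$. Hence $C_{\rm bp}\le121$.

*Lower bound on $C$.* For $a\in\{2,3\}$, greedily choose a code in $\Sigma^{an}$ whose distinct words agree in fewer than $n$ coordinates. Each chosen word excludes at most $2^{an}|\Sigma|^{(a-1)n}$ words, so we obtain at least $2^{(64-a)n}$ codewords.

Alice sends a word of the $a=3$ code in coordinates 1, 2, 3, and a word of the $a=2$ code in coordinates 4, 5. The rate is at least 123. Suppose two distinct codewords fit the same output.

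If their first components differ, let $a_t$ count their agreements among coordinates 1, 2, 3 at time $t$. The output costs 3 when $a_t=0$, and at least 2 when $a_t\in\{1,2\}$. Its total cost is at least $\sum_t(3-a_t)>2n$.

If their first components are equal, let $a_t$ count their agreements among coordinates 4, 5. The output costs 4 when $a_t=0$, and at least 2 when $a_t=1$. Its total cost is at least $\sum_t(4-2a_t)>2n$.

Both cases exceed the budget. So the code has zero error, even against a jammer who knows the codeword in advance. ∎

The gap in [ZJLS] lies in the converse. That proof fixes a completely positive joint type of codeword pairs before transmission. It later applies the generalized Plotkin bound to words drawn from Bob's posterior. The bound supplies a pair with *some* completely positive type, but the proof needs the type fixed earlier. In our code, two typical words have different first components, whereas after $\lceil n/3\rceil$ idle steps all remaining candidates have the same one. The results of [CJL1, CJL2] are not affected.

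## 3. The channel $W_h$

Assume $N\ge1$. Index the pairs $(I,i)$ with $i\in I\subseteq[N]$ by the odd numbers $j=3,5,\dots,m$. Put
$$r=h([N])+1,\quad s=r+m,\quad L=4m+3,\quad R=1+s+r,\quad Q=3L^3R.$$
Write the blocklength as $Ln$. *Phase $k$* consists of the positions $(k-1)n<t\le kn$.

**Inputs.** A symbol consists of a *label* $w\in[L]$, a *flag* that is on or off, and the following binary registers.

| Register | $b$ | $u$ | $a$ | $p$ | $z_I$, for $\emptyset\ne I\subseteq[N]$ | $d_i$, for $i\in[N]$ | $q_M$ and $q_S$ |
|---|---|---|---|---|---|---|---|
| Bits | $1$ | $s$ | $r$ | $s$ | $h(I)$ | $r$ | $Q+1$ each |

The first bit of $p$ is called $e$. The *check bit* of a symbol is $e$ if $w\le m+1$, and $b$ otherwise. Its *weight* is $2w-1$. The input constraint is that each label $k\ge2$ occurs at most $n$ times.

**States.** Besides the idle and pair states there are *views*, each with a *mode* in $\{1,3,\dots,m\}\cup\{L\}$. For each row below and each value of the bits shown, there is one state. Its set consists of the symbols having that value.

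| View | Mode | Bits shown |
|---|---|---|
| $A_1$ | $1$ | $b,p$ |
| $A_j$, where $j$ indexes $(I,i)$ | $j$ | $b,z_I,d_i$, and the first $m-j+1$ bits of $p$ |
| $A'_j$, for $j=3,5,\dots,m$ | $j$ | $b,e$ |
| $B$ | $L$ | $b,u,a$ |
| $B_I^z$, for $I\neq\emptyset$ | $L$ | $b,u,z_I$, and the first $r-h(I)$ bits of $a$ |
| $B_I^d$, for $I\neq\emptyset$ | $L$ | $b,u,(d_i)_{i\in I}$, and the first $r-h(I)$ bits of $a$ |

We make two modifications:

- Remove all symbols of label 1 from the sets of $A'_j$.
- Add to each set of $B$ all flagged symbols with the same value of $b$.

Every view still determines $b$, and every view of mode at most $m$ determines $e$.

**Costs.** A view of mode $j$ has
$$c_1=1/j,\qquad c_2=(j^2-1)/j,\qquad c_3=0.$$
All costs of a pair state are zero, with two exceptions:

- $c_2=2(2k-1)$ if both symbols have label $k$ and their check bits differ.
- $c_3=2$ if their bits $b$ differ and, in addition, either both are flagged or both have label $L$ and the same $u$.

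The total budgets for $c_1,c_2,c_3$ are $n$, $(L^2-1)n$ and $n$, respectively.

**How the channel works.** James can play views of mode $L$ throughout. This forces lower bounds on entropies in any code of rate $R$.

He can also play mode $j\le m$ for $j$ phases and then try to confuse two codewords using pair states. The third budget stops him only if Bob can already predict $u$ at the positions of label $L$. This forces matching upper bounds.

The difficulty for Alice is that James can mix these attacks. Because $j^2$ is strictly convex, a mixture must leave some positions almost unjammed. The long registers $q_M,q_S$ at those positions make up for the damage.

**Proof of Theorem 2, parts 1 and 2.** Part 1 holds by construction. James can play $B$ throughout, allowing only $2^{RLn}$ outputs. So the capacity is at most $R$, with or without shared randomness.

With shared randomness, use a secret codebook with all labels 1, all flags off, and all registers independent and uniform. Suppose the output has $t_jn$ views of mode $j$ and $\nu n$ other positions. The first budget gives $\sum_jt_j/j\le1$, so
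$$\nu=L-\sum_jt_j\ge\sum_jt_j(L/j-1)\ge\sum_{j\le m}t_j.$$
A wrong codeword is independent of the output. Since $Q\ge2R$, it fits with probability at most $2^{-(Rt_L+Q\nu)n}\le2^{-RLn}$. Every rate below $R$ is therefore achievable. ∎

The next two sections prove part 3.

## 4. If $C=R$, then $h$ is almost entropic

Suppose $C=R$. Choose codes of length $Ln$, with $n\to\infty$, that have $2^{RLn-o(n)}$ messages and vanishing error. The message $M$ and codeword $X$ satisfy
$$\max_\mu\Pr(M=\mu)\le2^{-RLn+o(n)},\qquad \sup_{\text{jammers}}\Pr(\text{error})=o(1).\tag{1}$$
These properties survive passing to a subsequence. They also survive conditioning $(M,X)$ on an event whose probability is bounded away from zero. We use both operations below. Every strategy we describe idles whenever it would otherwise exceed a budget.

By (1) and Fano's inequality, the output $Y$ of any jammer satisfies
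$$H(Y)\ge I(X;Y)\ge RLn-o(n).\tag{2}$$

### 4.1 Lower bounds on entropy

Let James play $B$ throughout, replacing the first bit of $a$ by a fair coin at each flagged position. Then $H(Y)\le RLn$, and $H(Y|X)$ equals the expected number of flags. By (2), that number is $o(n)$. After conditioning, we may assume that every codeword has $o(n)$ flags.

Let $T$ consist of all registers $b,u,a$ of $X$, except for the registers $a$ in phase 1. Its length is $|T|=(RL-r)n$ bits. Let $\mathbf z_I,\mathbf d_i$ be the contents of $z_I,d_i$ in phase 1, and put $\mathbf d_I=(\mathbf d_i)_{i\in I}$.

Apply (2) when James plays $B$, $B_I^z$ or $B_I^d$ in phase 1, and $B$ afterwards, always showing the true values. This gives
$$H(T)\ge|T|-o(n),\tag{3}$$
$$H(\mathbf z_I|T)\ge h(I)n-o(n),\qquad H(\mathbf d_I|T)\ge h(I)n-o(n).\tag{4}$$
These bounds follow from (1), so they remain valid after further conditioning.

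### 4.2 Bob must be able to predict future symbols

An *opening* is a deterministic causal rule for the first $t_0$ positions. At each position it either idles or plays a view whose set contains the input. Its output $Y_0$ determines the costs spent and the bits $b_1,\dots,b_{t_0}$.

**Lemma 4.** Fix $\delta>0$. Suppose an opening satisfies the following.

- (a) $Y_0$ takes at most $2^{(RL-1)n}$ values.
- (b) For every codeword, the $c_1$-cost spent is at most $n$. Moreover, the $c_2$-cost spent plus the total weight of the symbols after $t_0$ is at most $(L^2-1-\delta)n$.

Then $I(T;Y_0)\ge t_0+sn-o(n)$.

**Proof.** Given $Y_0$, let $(M^1,X^1),(M^2,X^2),\dots$ be independent samples from the posterior, with the first being the actual transmission.

Call two samples *confusable* if James stays within all budgets by playing their pair state wherever they differ after $t_0$, and idling elsewhere. James can draw $X^2$ himself and play this way causally. For a confusable pair, exchanging the samples leaves the output unchanged. Hence the error probability is at least
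$$\tfrac12\Pr(\text{the pair is confusable and }M^1\ne M^2).$$
By (a) and (1),
$$\Pr(M^1=M^2)\le\sum_y\max_\mu\Pr(M=\mu,Y_0=y)=o(1).$$
So two samples are confusable with probability $o(1)$.

For $t>t_0$, put $V_t=u_t$ if $w_t=L$, and $V_t=*$ otherwise. At most $n$ entries of $V$ differ from $*$. Fix $\varepsilon>0$. Call two samples *close* if $V_t=V'_t\ne*$ at $(1-\varepsilon)n$ or more positions.

*Claim.* There is a constant $k_1$ such that, for large $n$, any $k_1$ samples contain a pair that is close or confusable.

Suppose not, and colour each pair by a budget that it violates, the second or the third. Fix an integer $k_0>\max(L^2/\delta,\,1+2/\varepsilon)$. If $k_1$ is large enough, Ramsey's theorem gives $k_0$ samples whose pairs all have one colour. We use the fact that among $\lambda$ bits, at most $\lambda^2/2$ ordered pairs differ.

Consider $c_2$ first. If $\lambda_k$ of these samples have label $k$ at some position, their cost there, summed over ordered pairs, is at most
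$$\sum_k(2k-1)\lambda_k^2\le k_0\sum_k(2k-1)\lambda_k.$$
Let $\rho\le L^2n$ be the remaining second budget. By (b), the average pair costs at most $\frac{k_0}{k_0-1}(\rho-\delta n)\le\rho$. So the pairs cannot all violate the second budget.

For $c_3$, flags contribute $o(n)$ to each pair. Apart from flags, a group of $\lambda$ samples sharing a value $V_t\ne*$ contributes at most $\lambda^2=\lambda(\lambda-1)+\lambda$ over ordered pairs. No pair is close, so the sum over all groups and positions is at most $k_0(k_0-1)(1-\varepsilon)n+k_0n$. The average pair therefore costs at most
$$\Big(1-\varepsilon+\frac1{k_0-1}\Big)n+o(n)<n.$$
This proves the claim.

Now take $k_2=\lceil k_1/\varepsilon\rceil$ samples. With probability $1-o(1)$, no two are confusable. In that event, fewer than $k_1$ of them are close to no other sample. By exchangeability, $X^1$ is close to another sample with probability at least $1-\varepsilon-o(1)$.

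When it is, $V^1$ can be described by naming that sample and correcting at most $2\varepsilon n$ entries. Otherwise we describe $V^1$ in full. Thus
$$H(V^1|Y_0)=H(V^1|Y_0,X^2,\dots,X^{k_2})\le O\big(\varepsilon\log(1/\varepsilon)\big)n+o(n).$$
Since $\varepsilon$ is arbitrary, $H(V|Y_0)=o(n)$. For the same reason, the expected number of entries $V_t\ne*$ is $n-o(n)$.

Finally, $Y_0$ and $V$ determine $t_0$ bits $b$ of $T$, and $s$ further bits for each entry $V_t\ne*$. Hence $H(T|Y_0)\le|T|-t_0-sn+o(n)$. Combine this with (3). ∎

### 4.3 Upper bounds on entropy

We first show that, with high probability, only $o(n)$ symbols of label 1 occur after phase 1. Otherwise there are $\beta>0$ and a subsequence on which at least $\beta n$ such symbols occur with probability at least $\beta$. Condition on this event.

By the input constraint, the total weight after phase 1 is then at most $(L^2-1-2\beta)n$. Let James open with $A_1$ for $t_0=\lceil(1-\beta/(2L))n\rceil$ positions. This has zero $c_2$-cost, and the rest of phase 1 has weight at most $\beta n$. Lemma 4 applies with $\delta=\beta$ and gives
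$$(1+s)t_0\ge H(Y_0)\ge t_0+sn-o(n).$$
This is a contradiction. After conditioning, we may therefore assume that every codeword has $o(n)$ symbols of label 1 after phase 1.

Now let $j$ index $(I,i)$, and fix a small $\delta>0$. James uses this opening:

1. Play $A_j$ in phase 1.
2. Play $A'_j$ in phases $2,\dots,j$, idling at symbols of label 1.
3. Idle for another $\lceil\delta n\rceil$ positions.

He spends at most $n$ of the first budget and $(j^2-1)n$ of the second. The weight after phase $j$ is at most $(L^2-j^2)n$, and every symbol has weight at least 1. So (b) holds.

The output $Y_0$ is determined by $\mathbf z_I,\mathbf d_i$, together with $jn$ bits $b$, $mn$ bits of $p$, and $O(\delta n)+o(n)$ bits describing the idle positions and their contents. In particular, (a) holds for small $\delta$. Lemma 4 gives
$$I(T;\mathbf z_I,\mathbf d_i)+(j+m)n+O(\delta n)\ge(j+s)n-o(n).$$
Since $s-m=r$ and $\delta$ is arbitrary, $I(T;\mathbf z_I,\mathbf d_i)\ge rn-o(n)$. The pair $(\mathbf z_I,\mathbf d_i)$ has $(h(I)+r)n$ bits, so
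$$H(\mathbf z_I,\mathbf d_i|T)\le h(I)n+o(n).$$
With (4), this gives $H(\mathbf d_i|\mathbf z_I,T)=o(n)$ for every $i\in I$. Therefore $H(\mathbf d_I|T)\le h(I)n+o(n)$. Using (4) again,
$$\tfrac1nH(\mathbf d_I|T)\longrightarrow h(I)\quad\text{for every }I.$$

The almost entropic functions form a closed convex cone [ZY]. The function $I\mapsto H(\mathbf d_I|T)$ is an average of entropy functions. Hence $h$ is almost entropic. ∎

## 5. If $h$ is almost entropic, then $C=R$

Let $1/\delta$ be a large integer, and put $\varepsilon=\delta^2$. Constants in $O(\varepsilon)$ depend only on the channel.

Take $n$ to be a large multiple of $1/\varepsilon$. Other blocklengths are handled by appending a bounded number of fixed symbols of label 1, which Bob ignores. This raises the budgets by $O(1)$, and we allow for that below.

### 5.1 The code

Choose random variables $\xi_1,\dots,\xi_N$ with $|H(\xi_I)-h(I)|<\varepsilon$ for all $I$. Let $\Omega$ be a type class of length $n$ whose type tends to their joint law. For $\omega\in\Omega$, let $Z_I$ be its projection onto the components in $I$.

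For large $n$, the number of values of $Z_I$ lies between $2^{(h(I)-\varepsilon)n}$ and $2^{(h(I)+\varepsilon)n}$. By permutation symmetry, these values occur equally often. Since $h(\{i\})+\varepsilon<r$, we may regard the values of $Z_i=Z_{\{i\}}$ as distinct strings of $rn$ bits.

A message is a tuple $M=(S_1,S_2,\omega,M_0)$ with
$$S_1\in\{0,1\}^{rn},\qquad S_2\in\{0,1\}^{(m-\delta)n},\qquad\omega\in\Omega.$$
Choose the range of $M_0$ as large as possible subject to
$$|\mathcal M|\le2^{(RL-(R+2)\delta)n},\tag{5}$$
where $\mathcal M$ is the message set. The rate tends to $R-(R+2)\delta/L$.

Put $S=(S_1,S_2)$ and $D_i=S_1\oplus Z_i$. The functions $M,S,Z_I,D_i$ of the message are called *variables*. Let $\mathcal V$ be the set of variables.

Alice uses label $k$ throughout phase $k$. She flags exactly the last $\delta n$ positions of phase $L-1$. Each register is assigned a variable:

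- The registers $p$ and $q_S$ are assigned $S$ throughout.
- In phase $L$, the register $u$ is assigned $S$.
- In phase 1, the registers $z_I$ and $d_i$ are assigned $Z_I$ and $D_i$.
- Everything else is assigned $M$.

Divide time into chunks of length $\varepsilon n$. For each chunk, Alice privately draws a fresh uniform *key* from $[n^2]$. The content of each register during that chunk is read from a public table, indexed by the value of the register's variable. The tables for $b$ and $p$, and only those, are also indexed by the key. All table bits are chosen independently and uniformly.

A message is *consistent* with an output prefix if its codeword fits that prefix for some choice of keys. Bob decodes to the unique message consistent with the whole output, if there is one.

### 5.2 Two properties of the tables

Fix a chunk and two distinct values $v,v'$ of $M$. A key is *bad for $(v,v')$* if the $b$-string it gives to $v$ has relative distance less than $\frac12-\varepsilon$ from the $b$-string of $v'$ under some key. Define bad keys for distinct values of $S$ in the same way, using $e$-strings.

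**Lemma 5.** With probability $1-o(1)$ over the tables, every such pair has at most $n$ bad keys in every chunk.

**Proof.** Fix the strings of $v'$. By Hoeffding's inequality, the keys are bad independently, each with probability at most $n^2\exp(-2\varepsilon^3n)$. The probability of $n$ or more bad keys is at most $(n^4\exp(-2\varepsilon^3n))^n$. There are only $2^{O(n)}$ choices of pair and chunk. ∎

Call an output position *open* if it holds an input symbol or a pair state. We count *revealed bits* as follows.

- At an unflagged position, a view reveals the bits it shows.
- At a flagged position, a view counts as revealing nothing.
- An open position reveals $Q$ bits of each of $q_M$ and $q_S$, since it confines each to at most two values.

Fix an output prefix. For $\mathcal U\subseteq\mathcal V$, let $n\operatorname{rev}(\mathcal U)$ be the number of revealed bits in registers assigned to variables in $\mathcal U$.

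For $F\subseteq\mathcal U$, let $2^{n\phi(\mathcal U|F)}$ be the largest number of joint values that the variables in $\mathcal U$ take when those in $F$ are fixed. Call $F$ an *agreement set* if it is exactly the set of variables in $\mathcal U$ on which some two messages agree.

**Lemma 6.** There is a constant $\ell$ such that, with probability $1-o(1)$ over the tables, the following holds for all output prefixes and all $\zeta\in\mathcal U\subseteq\mathcal V$. If every agreement set $F\subseteq\mathcal U\setminus\{\zeta\}$ satisfies
$$\operatorname{rev}(\mathcal U\setminus F)\ge\phi(\mathcal U|F)+\varepsilon,\tag{6}$$
then $\zeta$ takes at most $\ell$ values on the consistent messages.

**Proof.** The sunflower lemma [ER] says that more than $d!(k-1)^d$ distinct sets of size $d$ include $k$ sets whose pairwise intersections are all equal. Put $\ell=|\mathcal V|!\,(k-1)^{|\mathcal V|}$, with $k\ge2$ chosen below.

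Suppose $\zeta$ takes more than $\ell$ values, and choose one consistent message $\mu$ for each value. Apply the sunflower lemma to the sets $\{(\chi,\chi(\mu)):\chi\in\mathcal U\}$. We obtain $k$ messages and an agreement set $F$ omitting $\zeta$. On these messages, each variable in $F$ is constant, and each variable in $\mathcal U\setminus F$ takes $k$ distinct values.

The prefix, the sets $\mathcal U,F$, and the common values on $F$ can be chosen in at most $2^{\kappa n}$ ways, where $\kappa$ does not depend on $k$. The remaining values on $\mathcal U$ can be chosen in at most $2^{kn\phi(\mathcal U|F)}$ ways, and the keys in $2^{o(n)}$ ways.

For each choice, the table entries belonging to $\mathcal U\setminus F$ are distinct and hence independent. They all fit with probability at most $2^{-kn\operatorname{rev}(\mathcal U\setminus F)}$. The union bound over choices satisfying (6) is $2^{(\kappa-k\varepsilon)n+o(n)}$. Take $k>\kappa/\varepsilon$. ∎

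Fix tables satisfying both lemmas.

### 5.3 Cheap prefixes have short lists

Let $\mathcal L_M(\tau)$ be the set of messages consistent with the first $\tau n$ outputs. Let $\mathcal L_S(\tau)$ be the set of their values of $S$. On $[0,L]$, define
$$\Psi(x)=x+2\sum_{k=1}^{L-1}(x-k)^+.$$
This function equals $x^2$ at integers and has slope $2k-1$ on $[k-1,k]$.

**Lemma 7.** Suppose an output prefix of length $\tau n$ has $c_1$-cost at most $(1+\varepsilon)n$ and $c_2$-cost at most $(\Psi(\tau)-1+3L^2\varepsilon)n$. Then $|\mathcal L_S(\tau)|\le\ell$. If $\tau\ge m+1$, then also $|\mathcal L_M(\tau)|\le\ell$.

**Proof.** Suppose the prefix has $t_jn$ views of mode $j$ and $\nu n$ open positions. Define a random mode $J$ by
$$\Pr(J=j)=\frac{t_j}{(1+\varepsilon)j}\qquad(j\ne1),$$
giving the remaining probability to mode 1. The bound on $c_1$ shows that this is a probability distribution, and that $t_j\le j\Pr(J=j)+O(\varepsilon)$ for every mode. With the bound on $c_2$, we get
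$$\nu\ge\tau-\mathbb EJ-O(\varepsilon),\qquad \mathbb E\Psi(J)\le\Psi(\tau)+O(\varepsilon).\tag{7}$$

From now on, let $j$ be a mode that is a median of $J$, and put $\eta=\Pr(J\ne j)$. For each $k$,
$$\mathbb E(J-k)^+-(\mathbb EJ-k)^+=\min\{\mathbb E(J-k)^+,\ \mathbb E(k-J)^+\}.$$
All modes are odd. So the right side is at least $\Pr(J>j)$ for $k=j+1$, and at least $\Pr(J<j)$ for $k=j-1$. Hence $\mathbb E\Psi(J)\ge\Psi(\mathbb EJ)+2\eta$. The slopes of $\Psi$ lie in $[1,2L]$, so (7) gives
$$\tau-\mathbb EJ\ge\eta/L-O(\varepsilon),\qquad \eta\le L\nu+O(\varepsilon).$$

Among the first $jn$ positions, call one *exceptional* if it lies beyond the prefix or does not hold a view of mode $j$. Let there be $\beta n$ such positions. Both $(j-\tau)^+$ and $\sum_{j'\ne j}t_{j'}$ are at most $L\eta+O(\varepsilon)$. Also $t_j\le j+O(\varepsilon)$. Therefore
$$\beta\le3L^2\nu+O(\varepsilon),\qquad\tau-j\le3L^2\nu+O(\varepsilon).\tag{8}$$
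In particular,
$$Q\nu\ge R\beta-O(\varepsilon).\tag{9}$$
Thus either of $q_M,q_S$ makes up for a loss of $R$ bits at every exceptional position.

*Case 1: $j\le m$.* We apply Lemma 6 with $\zeta=S$.

If $j=1$, take $\mathcal U=\{S\}$. By (9), $\operatorname{rev}(\{S\})\ge s-O(\varepsilon)$. Since $S$ has $(s-\delta)n$ bits, (6) holds.

If $j$ indexes $(I,i)$, take $\mathcal U=\{S,Z_I,D_i\}$. These variables are determined by $(S_2,Z_I,D_i)$, because $S_1=D_i\oplus Z_i$. After division by $n$, the logarithmic sizes of these three components are at most
$$m-\delta,\qquad h(I)+\varepsilon,\qquad r.$$
A view of mode $j$ in phase 1 must be $A_j$, because the label there is 1. With no exceptional positions, the views of mode $j$ would therefore reveal at least $mn$, $h(I)n$ and $rn$ bits assigned to $S$, $Z_I$ and $D_i$, respectively. An exceptional position loses at most $R$ of these bits. By (9), every $F$ omitting $S$ satisfies
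$$\operatorname{rev}(\mathcal U\setminus F)-\phi(\mathcal U|F)\ge\delta-O(\varepsilon).$$
So (6) holds again, and $|\mathcal L_S(\tau)|\le\ell$.

If also $\tau\ge m+1$, then (8) gives $Q\nu\ge RL-O(\varepsilon)$. By (5), Lemma 6 with $\mathcal U=\{M\}$ gives $|\mathcal L_M(\tau)|\le\ell$.

*Case 2: $j=L$.* Take $\zeta=M$ and $\mathcal U=\mathcal V$. Let $F$ be an agreement set omitting $M$, and put $G=\{i:Z_i\in F\}$. Let $\iota=1$ if $S\in F$, and $\iota=0$ otherwise. Define
$$\lambda=\begin{cases}r&\text{if }S\notin F\text{ and some }D_i\in F,\\ h(G)&\text{otherwise.}\end{cases}$$
For a uniform message, each $D_i$ is uniform, and $S,Z_G$ are independent and uniform on their ranges. So (5) gives
$$\phi(\mathcal V|F)\le RL-(R+2)\delta-\lambda-(s-\delta)\iota+\varepsilon.\tag{10}$$

Every view of mode $L$ in phase 1 reveals at least $R-\lambda$ bits assigned to variables outside $F$. This is clear for $B$. The views $B_I^z,B_I^d$ reveal $R-h(I)$ bits assigned to $M$, which suffices if $\lambda=r$ or $I\subseteq G$. In the remaining case, choose $i\in I\setminus G$. Then $Z_I\notin F$. Also $D_i\notin F$, since otherwise $S\in F$ and hence $Z_i\in F$. So these views reveal at least $R$ such bits.

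After phase 1, a view of mode $L$ at an unflagged position reveals at least $R$ such bits, or $R-s\iota$ in phase $L$. Using (9),
$$\operatorname{rev}(\mathcal V\setminus F)\ge RL-R\delta-\lambda-s\iota-O(\varepsilon).$$
This exceeds (10) by at least $\delta-O(\varepsilon)$. So (6) holds, and $|\mathcal L_S(\tau)|\le|\mathcal L_M(\tau)|\le\ell$. ∎

### 5.4 Unique decoding

Fix the message and a causal jammer. Let $\tau_S$ and $\tau_M$ be the first multiples of $\varepsilon$ at which the respective lists have size at most $\ell$. Lemma 7 applies at $\tau=L$, so $0<\tau_S\le\tau_M\le L$.

The key of each chunk is independent of all earlier outputs. By Lemma 5 and a union bound, the following statements both hold with probability at least $1-2L\ell/(\varepsilon n)$.

- In every chunk after $\tau_S$, the transmitted $e$-string has relative distance at least $\frac12-\varepsilon$ from every $e$-string of every wrong value in $\mathcal L_S(\tau_S)$.
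- In every chunk after $\tau_M$, the same holds for $b$-strings and wrong messages in $\mathcal L_M(\tau_M)$.

Assume both. Suppose that a codeword $x'$ of a wrong message $M'$ fits the whole output, and let $S'$ be its value of $S$.

Wherever $x$ and $x'$ differ in $b$, the output must be their pair state. Wherever they differ in $e$, it must be their pair state or a view of mode $L$. Such a view has $c_2\ge L-1\ge2(2k-1)$ for every $k\le m+1$. Consequently, every position of phase $k$ where their check bits differ has $c_2$-cost at least $2(2k-1)$.

First suppose that $\tau_M\le m+1$ and $S'=S$. The two words have the same $u$ throughout phase $L$. That phase and the flagged positions have total $c_3$-cost at least
$$(1-2\varepsilon)(1+\delta)n.$$
This exceeds the third budget.

In the remaining cases, put $\tau=\tau_M$ if $\tau_M>m+1$. Otherwise $S'\ne S$, and we put $\tau=\tau_S$. Either way, the check bits differ in at least a $\frac12-\varepsilon$ fraction of every chunk after $\tau$. The $c_2$-cost after $\tau$ is therefore at least
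$$(1-2\varepsilon)(L^2-\Psi(\tau))n.$$
Subtracting from the budget, the prefix of length $(\tau-\varepsilon)n$ has $c_2$-cost at most
$$(\Psi(\tau-\varepsilon)-1+3L^2\varepsilon)n.$$
So Lemma 7 applies to that prefix. If $\tau=\tau_M>m+1$, then $\tau-\varepsilon\ge m+1$, contradicting the minimality of $\tau_M$. Otherwise it contradicts the minimality of $\tau_S$.

Thus no wrong message is consistent, and the maximal error probability tends to zero. Letting $\delta\to0$ gives $C\ge R$. This completes the proof of Theorem 2. ∎

## 6. Consequences and limits

**Proof of Corollary 3.** An integer-valued function that is not monotone, or has $h(\emptyset)\ne0$, is not almost entropic. Both conditions can be checked directly. For every other $h$, Theorem 2 reduces the problem in Yashfe's theorem to each of the first two questions.

Given a finite-letter formula, one could compute a first-order sentence over $(\mathbb R,+,\cdot,<,\exp)$ expressing $C(W_h)=R$. Macintyre and Wilkie [MW] proved that the theory of this structure is decidable if Schanuel's conjecture holds. This would contradict part 1. ∎

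Two questions remain open.

First, our undecidability proof uses three costs and an input constraint. For one cost, Theorem 1 refutes the proposed formula, but we neither determine the capacity nor prove it undecidable.

Second, our result concerns the exact capacity. It does not exclude limiting formulas or numerical approximation. However, an algorithm approximating $C$ to any prescribed accuracy would detect $C(W_h)<R$ whenever it holds. It would therefore enumerate the integer-valued functions that are not almost entropic. The existence of such an enumeration, stated for matroids, is a conjecture in [KT].

## References

[A] R. Ahlswede, A note on the existence of the weak capacity for channels with arbitrarily varying channel probability functions and its relation to Shannon's zero error capacity, *Ann. Math. Statist.* 41 (1970).

[BS] R. Bassily and A. Smith, Causal erasure channels, SODA 2014.

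[BSP] H. Boche, R. F. Schaefer and H. V. Poor, Denial-of-service attacks on communication systems: detectability and jammer knowledge, *IEEE Trans. Signal Process.* 68 (2020).

[CG] T. Chan and A. Grant, Dualities between entropy functions and network codes, *IEEE Trans. Inf. Theory* 54 (2008).

[CJL1] Z. Chen, S. Jaggi and M. Langberg, A characterization of the capacity of online (causal) binary channels, STOC 2015.

[CJL2] Z. Chen, S. Jaggi and M. Langberg, The capacity of online (causal) $q$-ary error-erasure channels, *IEEE Trans. Inf. Theory* 65 (2019).

[CN] I. Csiszár and P. Narayan, The capacity of the arbitrarily varying channel revisited: positivity, constraints, *IEEE Trans. Inf. Theory* 34 (1988).

[CY] T. Chan and R. W. Yeung, On a relation between information inequalities and group theory, *IEEE Trans. Inf. Theory* 48 (2002).

[DJLS] B. K. Dey, S. Jaggi, M. Langberg and A. D. Sarwate, Upper bounds on the capacity of binary channels with causal adversaries, *IEEE Trans. Inf. Theory* 59 (2013).

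[EP] D. Elkouss and D. Pérez-García, Memory effects can make the transmission capability of a communication channel uncomputable, *Nature Communications* 9 (2018).

[ER] P. Erdős and R. Rado, Intersection theorems for systems of sets, *J. London Math. Soc.* 35 (1960).

[KT] A. Kupavskii and N. Terekhov, Almost entropic matroids and $(k,L)$-systems, arXiv:2610.27892.

[KY] L. Kühne and G. Yashfe, On entropic and almost multilinear representability of matroids, *Duke Math. J.*

[LDJLS] T. Li, B. K. Dey, S. Jaggi, M. Langberg and A. D. Sarwate, Quadratically constrained channels with causal adversaries, arXiv:1805.03319.

[Li] C. T. Li, Undecidability of network coding, conditional information inequalities, and conditional independence implication, *IEEE Trans. Inf. Theory* 69 (2023).

[MW] A. Macintyre and A. J. Wilkie, On the decidability of the real exponential field, in *Kreiseliana*, A K Peters, 1996.

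[SRL] V. Suresh, E. Ruzomberka and D. J. Love, Stochastic-adversarial channels: online adversaries with feedback snooping, arXiv:2104.07194.

[WBBJ] X. Wang, A. J. Budkuley, A. Bogdanov and S. Jaggi, When are large codes possible for AVCs?, ISIT 2019.

[Y] G. Yashfe, On the recognition problem for limits of entropy functions, arXiv:2509.06302.

[ZJLS] Y. Zhang, S. Jaggi, M. Langberg and A. D. Sarwate, The capacity of causal adversarial channels, ISIT 2022; arXiv:2205.06708.

[ZY] Z. Zhang and R. W. Yeung, A non-Shannon-type conditional inequality of information quantities, *IEEE Trans. Inf. Theory* 43 (1997).
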